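\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\subw}{\mathrm{subw}}
\newcommand{\adw}{\mathrm{adw}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\spr}{\mathrm{spread}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}

\title{Near-Optimality of Submodular Width:\\ A Multicommodity Flow Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For join queries on binary relations, treewidth determines the exponent of the evaluation time up to a logarithmic factor, assuming the Exponential Time Hypothesis (ETH). For relations of arbitrary arity, the role of treewidth is played by the submodular width, $\subw$. There the known lower bound on the exponent, due to Marx, is only of order $\subw^{1/4}$.

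We raise this bound to $\Omega(\subw/\log\subw)$, for every query hypergraph. We also show that submodular width is $O(\adw\sqrt{\log\adw})$, where $\adw$ is the adaptive width; the earlier bound was $O(\adw^4)$. Finally, we approximate both widths within $O(\sqrt{\log\subw})$ in randomized polynomial time, which is the ratio known for treewidth.

The proofs treat a query as a network with joint local capacity constraints and polymatroidal cut costs, as Kannan and Viswanath did for wireless networks. We prove an approximate max-flow min-cut theorem for this network. Its gap is logarithmic in the width, whatever the size of the query.
\end{abstract}

\section{Introduction}

A Boolean join query, or equivalently a constraint satisfaction problem, has a hypergraph $H$: the variables are the vertices and the relations are the hyperedges. For fixed $H$, an instance of size $N$ can be decided in time $N^{\subw(H)}(\log N)^{O(1)}$ \cite{ANS}. It is a basic question of database theory whether some queries can be evaluated far faster than this.

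We approach the question through multicommodity flows, with two goals:
\begin{itemize}
\item to determine the best exponent of every query up to a logarithmic factor, and
\item to estimate that exponent efficiently from the hypergraph.
\end{itemize}

\subsection{Prior Work}

\subsubsection{Algorithms and Lower Bounds for Queries}
When $H$ is a graph, Marx \cite{Marx10} showed that an exponent $o(\tw/\log\tw)$ contradicts the ETH, where $\tw$ is the treewidth. See \cite{CCMM} for a version with a fixed graph, and \cite{KMPS} for a short proof based on random routing. For hypergraphs, Marx \cite{Marx13} introduced submodular width and proved that it characterizes fixed-parameter tractability under the ETH. His lower bound excludes exponents $o(\subw^{1/4})$.

Later work sharpened the algorithms \cite{ANS}, combined them with fast matrix multiplication \cite{AHS}, and gave lower bounds from clique embeddings that are tight for particular queries \cite{FKZ}. To our knowledge, the fourth root has remained the best bound valid for all hypergraphs.

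\subsubsection{Comparing and Computing Widths}
Adaptive width \cite{Marx11} is defined like submodular width, but with modular functions. Marx \cite{Marx13} proved that $\adw\le\subw\le O(\adw^4)$. Bringmann and Gorbachev \cite{BG} study separations among such widths on graphs. Lanzinger \cite{Lan} relates submodular width to flows and to generalized hypertree width under additional hypotheses.

Feige, Hajiaghayi and Lee \cite{FHL} approximate treewidth within $O(\sqrt{\log\tw})$, and this is still the best known ratio \cite{Bon}. Fractional hypertree width has a polylogarithmic approximation \cite{KLSSX}, but it can be arbitrarily larger than $\subw$. We know of no earlier polynomial-time algorithm that approximates $\subw$ or $\adw$ within any function of the optimum.

\subsubsection{Polymatroidal Networks}
Kannan and Viswanath \cite{KV} model a wireless network by joint submodular constraints on the links that meet at a node. They then compare routing with cuts, using the $O(\log k)$ flow-cut theorem for $k$ commodities of \cite{CKRV}. That theorem extends \cite{LR,FHL}. Its proof maps the dual metric of the flow into a \emph{line} \cite{MR}. A threshold sweeping the line meets the links at a node in a correlated way, and submodularity turns this correlation into a bound on the cost.

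We follow the same plan, with two differences. First, our cuts are priced by one global polymatroid, which is only known to be bounded on each hyperedge. Marx \cite{Marx13} showed how to round single-commodity cuts for such costs, and Sec.~\ref{sec:cuts} is a self-contained reformulation of that part of his work. Second, the number of commodities is not bounded in terms of the width. Marx's polynomial loss arises in passing from cuts to concurrent flows, and this is the step we replace.

\subsection{Summary of Results}
The paper rests on the following principle, made precise in Theorem~\ref{thm:flow}.
\begin{quote}
{\bf Flow-Cut Principle:} {\em A hypergraph of submodular width $k$ supports an all-pairs flow of value $\Omega(k/\log k)$ in which the vertices of each hyperedge share one unit of capacity.}
\end{quote}
The logarithm here cannot be removed. Table~\ref{tab} lists the consequences of the principle and of its proof.

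\begin{table}[ht]
\centering
\begin{tabular}{||l|c|c|c||}
\hline\hline
Question & Previous & This paper & Theorem\\
\hline\hline
Exponent of a query, under ETH & $\Omega(\subw^{1/4})$ & $\Omega(\subw/\log\subw)$ & \ref{thm:eth}\\
\hline
Upper bound on $\subw$ & $O(\adw^4)$ & $O(\adw\sqrt{\log\adw})$ & \ref{thm:adw}\\
\hline
Approximating $\subw$ and $\adw$ & --- & $O(\sqrt{\log\subw})$ & \ref{thm:alg}\\
\hline
\end{tabular}
\caption{Results for general hypergraphs.}\label{tab}
\end{table}

On graphs, both widths lie between $(\tw+1)/2$ and $\tw+1$. An improvement to the first or third row would therefore improve the corresponding result for treewidth. We do not determine whether the factor $\sqrt{\log\adw}$ in the second row is necessary.

\subsection{Organization}
\begin{itemize}
\item Sec.~\ref{sec:model} defines the widths and the network model.
\item Sec.~\ref{sec:cuts} treats polymatroidal cuts. It shows that large width yields a measure on which every line embedding is concentrated.
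\item Sec.~\ref{sec:line} constructs line embeddings whose loss depends only on the width.
\item Sec.~\ref{sec:results} combines these to prove the main theorems. Three technical lemmas are proved in the appendices.
\end{itemize}

\section{Hypergraphs as Networks}\label{sec:model}

Let $H=(V,E)$ be a hypergraph with $n$ vertices, each lying in some hyperedge. Two distinct vertices are \emph{adjacent} if they share a hyperedge. Paths and components refer to this relation. Logarithms are to base $2$, and all implied constants are absolute unless stated otherwise.

\subsection{Queries and Widths}
An instance $I$ of $\CSP(H)$ gives a finite domain for each vertex and an explicit list of allowed tuples for each hyperedge. The question is whether some assignment is allowed by every hyperedge. We write $\|I\|$ for the length of the instance.

A \emph{tree decomposition} is a tree of vertex sets, called bags, such that every hyperedge lies in some bag and the bags containing any given vertex form a subtree. We use the standard fact that, for any probability measure $z$ on $V$, some bag $S$ leaves only components of mass at most $1/2$ in $H-S$.

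A \emph{polymatroid} is a monotone submodular function $b:2^V\to\R$ with $b(\emptyset)=0$. It is \emph{edge-dominated} if $b(e)\le1$ for all $e\in E$. The $b$-width of $H$ is the minimum, over tree decompositions, of the largest value of $b$ on a bag.

\begin{defn}
The submodular width $\subw(H)$ is the supremum of the $b$-width over all edge-dominated polymatroids $b$. The adaptive width $\adw(H)$ is the same supremum over modular $b$, that is, over weights $\mu\ge0$ with $\sum_{v\in e}\mu(v)\le1$ for all $e$.
\end{defn}

Clearly $1\le\adw\le\subw\le n$. Both widths are maxima over components, and an instance on one component extends trivially to $H$. We therefore assume that $H$ is connected.

\subsection{Flows and Prices}
Let $z$ be a probability measure on $V$. A \emph{routing} of $z$ is a random path $P$ whose two ends are independent samples from $z$; a path may be a single vertex. Its \emph{congestion} is $\max_e\E|P\cap e|$. Thus the vertices of a hyperedge draw on a common capacity. The \emph{flow value} $\phi(H)$ is the supremum of the reciprocal of the congestion, over all $z$ and all routings. Note that $\phi(H)\ge1$.

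The dual variables are \emph{prices} $s:E\to\R_{\ge0}$. We put
\[
|s|=\sum_e s(e),\qquad \ell_s(v)=\sum_{e\ni v}s(e).
\]
A map $f:V\to\R$ is an \emph{$s$-embedding} if $|f(u)-f(v)|\le\ell_s(u)+\ell_s(v)$ for all adjacent $u,v$. Its spread is $\spr_z(f)=\E|f(u)-f(v)|$, where $u,v$ are independent samples from $z$.

\begin{defn}
A probability measure $z$ is \emph{$k$-linked} if $z(e)\le1/k$ for every hyperedge $e$, and $\spr_z(f)\le|s|/k$ for all prices $s$ and all $s$-embeddings $f$.
\end{defn}

\subsection{Methodology}
\begin{enumerate}
\item Sweeping an $s$-embedding gives cuts that are cheap for any edge-dominated polymatroid. So large submodular width forces a linked measure to exist.
\item Prices of total $w$ can create only about $w$ well-separated locations, once the vertices of large length are set aside. So a dual solution can be mapped to the line with loss $\log w$, or $\sqrt{\log w}$ if it comes from unit vectors.
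\item A linked measure therefore has no cheap dual solution. Applied to two different relaxations, this gives a large flow and a large adaptive width.
\end{enumerate}

\section{Polymatroidal Cuts}\label{sec:cuts}

Fix an edge-dominated polymatroid $b$, and write $b(v\mid X)=b(X\cup\{v\})-b(X)$. This quantity is nonnegative, and it does not increase as $X$ grows.

\subsection{The Cost of a Cut}
We use the following cost, due to Marx \cite{Marx13}. Let $W$ be a linearly ordered set of vertices. For $v\in W$, put
\[
\mu_W(v)=b\bigl(v\mid\{u\in W: u\text{ precedes }v\text{ and is adjacent to }v\}\bigr).
\]
Put $\mu_W=0$ outside $W$, and let $\cost(W)=\sum_v\mu_W(v)$. A \emph{separation} of $U\subseteq V$ is a partition $(A,S,B)$ of $U$, with possibly empty parts, in which no vertex of $A$ is adjacent to a vertex of $B$.

\begin{lemma}\label{lem:cost}
\begin{enumerate}
\item[(a)] $b(W)\le\cost(W)$, and $\mu_W(e)\le1$ for every hyperedge $e$.
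\item[(b)] Let $(A,S,B)$ be a separation of $U\supseteq W$, with $S$ ordered. Let $W_A$ be $S$ followed by $W\cap A$. Then $\cost(W_A)\le\cost(S)+\mu_W(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conditioning each $v$ on all earlier vertices of $W$ can only lower its term, and the resulting sum telescopes to $b(W)$. Conditioning each $v\in e\cap W$ only on the earlier vertices of $e\cap W$ can only raise its term, and that sum telescopes to $b(e\cap W)\le1$. This proves (a). For (b), every earlier neighbor in $W$ of a vertex $v\in W\cap A$ lies in $A\cup S$, so it still precedes $v$ in $W_A$.
\end{proof}

\subsection{Sweeping the Line}
The next lemma takes the place of the Lov\'asz-extension bound in \cite{CKRV}. It is a version of Marx's rounding of fractional separators.

\begin{lemma}\label{lem:sweep}
Let $s$ be strictly positive prices, $f$ an $s$-embedding, and $U\subseteq V$. There are separations $(A_\theta,S_\theta,B_\theta)$ of $U$ for $\theta\in\R$, with $S_\theta$ ordered, such that $f<\theta$ on $A_\theta$, $f>\theta$ on $B_\theta$, and
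\[
\int_\R\cost(S_\theta)\,d\theta\le24|s|.
\]
\end{lemma}
\begin{proof}
See Appendix~\ref{app:sweep}.
\end{proof}

\subsection{Linked Measures}
The following theorem corresponds to Marx's theorem on highly connected sets. Its proof uses the usual recursive construction of tree decompositions.

\begin{theorem}\label{thm:linked}
If $\subw(H)\ge6$, then $H$ has a $(\subw(H)/288)$-linked measure.
\end{theorem}
\begin{proof}
Put $K=\subw(H)/3\ge2$, and choose $b$ whose $b$-width exceeds $2K$. Consider pairs $(U,W)$, where $W\subseteq U\subseteq V$ and $W$ is ordered with $\cost(W)\le K$. Let $H[U]$ have vertex set $U$ and hyperedges $e\cap U$. Call the pair \emph{bad} if $H[U]$ has no tree decomposition in which some bag contains $W$ and every bag has $b$-value at most $2K$. The pair $(V,\emptyset)$ is bad.

Choose a bad pair with $|U|$ minimum, then $|W|$ maximum, then $\cost(W)$ minimum. We have $W\ne U$, since otherwise one bag would do. Appending a vertex of $U\setminus W$ raises the cost by at most $1$, and enlarging $W$ preserves badness as long as the cost stays at most $K$. Hence $\cost(W)>K-1\ge K/2$. Write $\mu=\mu_W$.

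We claim that every separation $(A,S,B)$ of $U$, with any order on $S$, satisfies
\begin{equation}\label{eq:nosparse}
\cost(S)\ge\min\{\mu(A\cup S),\,\mu(B\cup S)\}.
\end{equation}
Suppose not. By Lemma~\ref{lem:cost}(b),
\[
\cost(W_A)<\mu(B\cup S)+\mu(A)=\cost(W),
\]
and the same holds for $W_B$. If $B=\emptyset$, then $W_A\supseteq W$, so $(U,W_A)$ is bad. It has either a larger set or the same set at smaller cost, contrary to our choice. The case $A=\emptyset$ is symmetric.

Otherwise $(A\cup S,W_A)$ and $(B\cup S,W_B)$ have fewer vertices, so neither is bad. Join their decompositions through a new bag $W_A\cup W_B=W\cup S$, attached to bags containing $W_A$ and $W_B$. The new bag has $b$-value at most $2K$ by Lemma~\ref{lem:cost}(a). So $(U,W)$ is not bad, a contradiction. This proves \eqref{eq:nosparse}.

Let $z=\mu/\cost(W)$. Lemma~\ref{lem:cost}(a) gives $z(e)\le2/K$. Let $f$ be an $s$-embedding. By raising all prices slightly and taking a limit, we may assume $s>0$. For the separations of Lemma~\ref{lem:sweep}, \eqref{eq:nosparse} gives
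\[
\cost(S_\theta)\ge\frac K2\,z(f\le\theta)\,z(f>\theta).
\]
The integral of $z(f\le\theta)z(f>\theta)$ over $\theta$ is $\spr_z(f)/2$. Hence $\spr_z(f)\le96|s|/K=288|s|/\subw(H)$.
\end{proof}

\section{Line Embeddings}\label{sec:line}

We now turn dual solutions into line embeddings. The solutions we need have the following form.

\begin{defn}
A \emph{fractional cut of weight $w$} for $z$ consists of prices $s$ with $|s|\le w$ and a pseudometric $\sigma:V\times V\to[0,1]$ such that
\begin{itemize}
\item $\sigma(u,v)\le\ell_s(u)+\ell_s(v)$ for all adjacent $u,v$, and
\item the \emph{average} $\E\,\sigma(u,v)$, over independent samples $u,v$ from $z$, is at least $1/4$.
\end{itemize}
The pseudometric, and the cut, are \emph{spherical} if $\sigma(u,v)=1-\langle x_u,x_v\rangle$ for some unit vectors $x_v$.
\end{defn}

Throughout this section, $\gamma(t)=\log t$ in the general case and $\gamma(t)=\sqrt{\log t}$ in the spherical case.

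\subsection{Reducing the Number of Terminals}
Replacing $\log n$ by the logarithm of the optimum is an idea of \cite{FHL}; see also \cite{KLSSX}. In our setting one expensive hyperedge can place any number of vertices far apart, so such vertices must be treated separately.

Fix $\Delta>0$, and call $v$ \emph{heavy} if $\ell_s(v)\ge\Delta$. Divide $V$ into \emph{parts}: each heavy vertex is a part, and so is each component that remains after the heavy vertices are deleted.

\begin{lemma}\label{lem:net}
Let $(s,\sigma)$ be a fractional cut of weight $w$. Every part $C$ has a subset $N$ with $|N|\le\max\{1,2w/\Delta\}$ such that each vertex of $C$ is within $\sigma$-distance $10\Delta$ of $N$.
\end{lemma}
\begin{proof}
We may assume that $C$ has no heavy vertex. Give each adjacent pair $u,v\in C$ the length $\ell_s(u)+\ell_s(v)<2\Delta$, and let $d$ be the resulting path metric on $C$. Then $\sigma\le d$ on $C$. Choose $N$ greedily as a maximal set with pairwise $d$-distances greater than $10\Delta$. It remains to bound $|N|$, and we may assume $|N|\ge2$.

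For $p\in N$, take a shortest path from $p$ to another point of $N$, with as few vertices as possible. This path is induced, because a chord is never longer than the subpath it replaces. So each hyperedge contains at most two of its vertices. Let $P_p$ be its shortest initial segment of length at least $2\Delta$. The length of $P_p$ is less than $4\Delta$. If $E_p$ is the set of hyperedges meeting $P_p$, then
\[
2\Delta\le2\sum_{v\in P_p}\ell_s(v)=2\sum_e s(e)\,|e\cap P_p|\le4\sum_{e\in E_p}s(e).
\]
A hyperedge in both $E_p$ and $E_q$ would give $d(p,q)<4\Delta+2\Delta+4\Delta$. So the sets $E_p$ are disjoint, and each has total price at least $\Delta/2$.
\end{proof}

\subsection{Separated Sets}
On the reduced set of terminals we use the known separation theorems of Leighton--Rao type and of Arora, Rao and Vazirani.

\begin{lemma}\label{lem:arv}
There is a constant $c_0>0$ with the following property. Let $\sigma$ be a pseudometric with values in $[0,1]$ on $m\ge2$ points, with average at least $1/16$ under a probability measure $y$. Then there are sets $A,B$ with $y(A),y(B)\ge c_0$ and $\sigma(A,B)\ge c_0/\gamma(m)$. In the spherical case they can be found in expected polynomial time.
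\end{lemma}
\begin{proof}
See Appendix~\ref{app:arv}.
\end{proof}

\subsection{The Embedding}
We will use a simple grouping fact. If a probability space is partitioned into sets of mass at most $1-a$, where $a\le1/3$, then the sets can be divided into two groups of mass at least $a$ each. Indeed, take a single set of mass at least $a$ if there is one, and otherwise add sets until the mass first reaches $a$.

\begin{theorem}\label{thm:line}
There are constants $0<c_1\le1/16$ and $C_1$ with the following property. If $z$ has a fractional cut of weight $w\ge2$, then there are prices $s'$ and an $s'$-embedding $f:V\to[0,1]$ with
\[
|s'|\le C_1w\gamma(w),\qquad z(f=0)\ge c_1,\qquad z(f=1)\ge c_1.
\]
In particular $\spr_z(f)\ge2c_1^2$. Given a spherical cut, $f$ can be found in expected polynomial time.
\end{theorem}
\begin{proof}
Let $(s,\sigma)$ be the cut. Fix a constant $0<\varepsilon\le1/320$ so small that $40\varepsilon(3+\log(1/\varepsilon))\le c_0$. Put $\Delta=\varepsilon/\gamma(w)$ and $s'=s/\Delta$, so that $|s'|\le w\gamma(w)/\varepsilon$.

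Suppose first that every part has mass at most $15/16$. Divide the parts into two groups of mass at least $1/16$, and let $f$ be the indicator of one group. If adjacent vertices lie in different parts, one of them is heavy, and so has $\ell_{s'}\ge1$. Hence $f$ is an $s'$-embedding.

Now suppose that a part $C$ has mass greater than $15/16$. Conditioned on $C$, the average of $\sigma$ is at least $1/4-2/16=1/8$. Move each vertex of $C$ to a nearest point of the set $N$ of Lemma~\ref{lem:net}, and let $y$ be the image of the conditioned measure. Its average is at least $1/8-20\Delta\ge1/16$. So $m=|N|$ satisfies $2\le m\le2w\gamma(w)/\varepsilon$, which gives
\[
\gamma(m)\le(3+\log(1/\varepsilon))\,\gamma(w).
\]
Lemma~\ref{lem:arv} yields $A,B\subseteq N$ at distance at least $c_0/\gamma(m)\ge40\Delta$. Their preimages $A',B'\subseteq C$ have $z$-mass at least $15c_0/16$ and are at distance at least $20\Delta$. Define, on all of $V$,
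\[
f(v)=\min\{1,\ \sigma(v,A')/\Delta\}.
\]
Then $f=0$ on $A'$ and $f=1$ on $B'$. Also $|f(u)-f(v)|\le\sigma(u,v)/\Delta$, so $f$ is an $s'$-embedding.
\end{proof}

Thus the loss in passing from a fractional cut to the line depends on the weight of the cut alone.

\section{Near-Optimality Results for Submodular Width}\label{sec:results}

\subsection{Flows and Cuts}

\begin{theorem}\label{thm:flow}
For every hypergraph $H$,
\[
\Omega\!\left(\frac{\subw(H)}{\log(2\,\subw(H))}\right)\le\phi(H)\le2\,\adw(H).
\]
\end{theorem}
\begin{proof}
For the upper bound, take a routing of $z$ with congestion $c$. The weights $\mu(v)=\Pr[v\in P]/c$ are edge-dominated. Every tree decomposition has a bag $S$ that leaves components of mass at most $1/2$. The path $P$ meets $S$ with probability at least $1/2$, so $\mu(S)\ge1/(2c)$.

For the lower bound, we may assume that $k=\subw(H)/288$ exceeds any fixed constant, because $\phi\ge1$. Let $z$ be the $k$-linked measure of Theorem~\ref{thm:linked}, and let $c$ be its least congestion. By the minimax theorem there are prices $s$ with $|s|=1$ such that $c$ is the expectation, over $u,v$ drawn from $z$, of the least value of $\sum_{x\in P}\ell_s(x)$ on a $u$--$v$ path $P$.

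Let $d$ be the path metric in which adjacent $u,v$ are joined at length $\ell_s(u)+\ell_s(v)$. The least value above equals $(d(u,v)+\ell_s(u)+\ell_s(v))/2$. Since $\E\,\ell_s(u)=\sum_e s(e)z(e)\le1/k$, we get
\begin{equation}\label{eq:dual}
c\le\tfrac12\,\E\,d(u,v)+1/k.
\end{equation}

Put $R=C_2(\log k)/k$, where $C_2=\max\{1,C_1/c_1^2\}$. For large $k$ we have $2\le1/R\le k$. We claim that some $d$-ball of radius $R$ has mass greater than $1/2$. If not, then $s/R$ and $\min\{1,d/R\}$ form a fractional cut of weight $1/R$. Theorem~\ref{thm:line} and the linkedness of $z$ then give
\[
2c_1^2\le\frac{C_1\log k}{Rk}\le c_1^2,
\]
which is false.

Let $v_0$ be the center of such a ball. The map $f=d(\cdot,v_0)$ is an $s$-embedding. Restricting one of the two samples to the ball gives
\[
1/k\ge\spr_z(f)\ge\tfrac12(\E f-R).
\]
So $\E\,d(u,v)\le2\,\E f\le2R+4/k$. By \eqref{eq:dual}, $c\le R+3/k=O((\log k)/k)$.
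\end{proof}

The lower bound is tight for cubic expanders, which have $\subw=\Omega(n)$. A routing of congestion $c$ has $z(v)\le c$ for all $v$, and $\E|P|\le nc$. If $c\le n^{-1/2}$, then every ball of radius $\frac14\log n$ has mass $o(1)$, so $\E|P|=\Omega(\log n)$. Hence $\phi=O(n/\log n)$.

\subsection{The Exponent of a Query}

We use the ETH in the form given by the Sparsification Lemma \cite{IPZ}: there is $\delta>0$ such that satisfiability of formulas with $m$ clauses, each of size at most three, cannot be decided in time $O(2^{\delta m})$. We may assume that each variable occurs in at most three clauses. Indeed, replacing a variable by a cycle of implications among copies multiplies $m$ by at most $4$, and we can decrease $\delta$ accordingly.

\begin{theorem}\label{thm:eth}
Assume the ETH. There are constants $\alpha>0$ and $k_0$ such that, for every fixed hypergraph $H$ with $k=\subw(H)\ge k_0$, no algorithm decides $\CSP(H)$ in time $O(\|I\|^{\alpha k/\log k})$.
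\end{theorem}

The implied constant may depend on $H$. In particular, no class of hypergraphs of unbounded submodular width admits an algorithm with running time $g(H)\,\|I\|^{o(\subw(H)/\log\subw(H))}$, for any function $g$.

The reduction follows \cite{Marx10,Marx13,KMPS}: we route the incidences of a formula through $H$.

\begin{lemma}\label{lem:place}
Fix $H$. Given such a formula with $m$ sufficiently large, one can find in deterministic polynomial time a home $h(\cdot)\in V$ for each variable and each clause, and a path from $h(x)$ to $h(Q)$ for each variable $x$ of each clause $Q$, so that every hyperedge meets at most $7m/\phi(H)$ of the paths.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:place}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eth}]
Write $\phi=\phi(H)$ and apply Lemma~\ref{lem:place}. Let $V_x$ be the union of the paths of the variable $x$. This set is connected. Put
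\[
\Gamma(v)=\{x:v\in V_x\},\qquad\Gamma(e)=\bigcup_{v\in e}\Gamma(v).
\]
Then $|\Gamma(e)|\le7m/\phi$, and all variables of a clause $Q$ lie in $\Gamma(h(Q))$.

The domain of $v$ consists of the truth assignments to $\Gamma(v)$ that satisfy every clause with home $v$. The hyperedge $e$ allows a tuple of domain elements if they are restrictions of a single assignment to $\Gamma(e)$.

A satisfying assignment of the formula gives a solution of this instance. Conversely, in a solution, adjacent vertices of $V_x$ agree on $x$. So $x$ has one value throughout $V_x$, and each clause is satisfied at its home.

The instance has size $m^{O(1)}2^{7m/\phi}$ and can be built in that time, with constants depending on $H$. If $\phi\ge14/\delta$, an algorithm with exponent $\delta\phi/14$ would decide the formula in time $m^{O(1)}2^{\delta m/2}$, contradicting the ETH. Theorem~\ref{thm:flow} now gives $\alpha$ and $k_0$.
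\end{proof}

Thus, under the ETH, the algorithm of \cite{ANS} has an exponent within a logarithmic factor of the best possible, for every query.

\subsection{Adaptive Width}

\begin{lemma}\label{lem:adw}
If $z(v)\le1/2$ for all $v$, then $z$ has a spherical fractional cut of weight $\adw(H)$ with average at least $1/2$.
\end{lemma}
\begin{proof}
Call $S\subseteq V$ balanced if every component of $H-S$ has mass at most $1/2$. For each edge-dominated weight $\mu$, some balanced set has $\mu(S)\le\adw(H)$. By the minimax theorem, there is a random balanced set $S$ with $\E\,\mu(S)\le\adw(H)$ for all such $\mu$. By linear programming duality, there are prices with $|s|\le\adw(H)$ and $\ell_s(v)\ge\Pr[v\in S]$ for all $v$.

Partition $V$ into the components of $H-S$ and the singletons of $S$. Let $\sigma(u,v)$ be the probability that $u$ and $v$ lie in different classes. This is a pseudometric. It is spherical: let $x_v$ have coordinate $\sqrt{\Pr[S]}$ at the pair $(S,\text{class of }v)$ for each $S$, and zero elsewhere. Adjacent vertices are separated only if one of them lies in $S$, so $\sigma(u,v)\le\ell_s(u)+\ell_s(v)$. Every class has mass at most $1/2$, so the average is at least $1/2$.
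\end{proof}

\begin{theorem}\label{thm:adw}
For every hypergraph, $\subw(H)=O\bigl(\adw(H)\sqrt{\log(2\,\adw(H))}\bigr)$.
\end{theorem}
\begin{proof}
We may assume that $k=\subw(H)/288\ge2$. The $k$-linked measure of Theorem~\ref{thm:linked} has $z(v)\le1/2$ for all $v$. Apply Lemma~\ref{lem:adw}, and then Theorem~\ref{thm:line} with $w=2\,\adw(H)$. Linkedness gives $2c_1^2\le C_1w\sqrt{\log w}/k$.
\end{proof}

Thus all widths defined by a class of functions between the modular and the submodular ones, including the entropic variant, agree up to this factor.

\subsection{Computing the Width}

The recursion in Theorem~\ref{thm:linked} depends on the polymatroid $b$, which an algorithm does not know. We search for the linked measure instead, by a branching form of the multiplicative weights method \cite{AHK}.

\begin{theorem}\label{thm:alg}
There is a zero-error randomized algorithm that, in expected time polynomial in $|V|+|E|$, computes a number $\omega\ge1$ with
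\[
\omega\le\adw(H)\le\subw(H)\le O\bigl(\omega\sqrt{\log(2\omega)}\bigr).
\]
\end{theorem}
\begin{proof}
It suffices to give a test that, for $w\ge2$, correctly reports either that $\adw(H)>w$ or that $\subw(H)\le C_3w\sqrt{\log w}$, for a constant $C_3$. Run the test for $w=2,4,8,\dots$ until the second answer appears, which happens at the latest when $w\ge n$. Then output $\omega=w/2$.

\emph{The test.} We explore a binary tree of depth $T=\lfloor4(\ln n)/c_1\rfloor+1$, which has $n^{O(1)}$ nodes. Each node carries positive weights on $V$, all equal to $1$ at the root. At a node of depth less than $T$, let $z$ be the normalized weights, and choose two sets $L_0,L_1$ as follows.
\begin{itemize}
\item If some vertex has $z(v)>1/2$, put $L_0=L_1=\{v\}$.
\item Otherwise, seek a spherical fractional cut for $z$ of weight $w$ and average at least $1/2$. This is a semidefinite program. If it is infeasible, stop and report $\adw(H)>w$, which is correct by Lemma~\ref{lem:adw}. If it is feasible, apply Theorem~\ref{thm:line} and put $L_i=\{f=i\}$.
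\end{itemize}
In child $i$, the weights on $L_i$ are halved. If the exploration never stops, we give the second answer.

An approximate solution of the program suffices. We only need a cut of weight $2w$ and average $1/4$. The other constraints can be restored by mixing in a small multiple of the point with $s\equiv1$ and $\sigma=1/2$ on distinct pairs, which satisfies them strictly.

\emph{Correctness.} Suppose that $\subw(H)>C_3w\sqrt{\log w}$ and that the exploration never stops. Let $z^*$ be $k$-linked, where $k=\subw(H)/288$, and put $\eta=c_1/4$. We claim that, if $C_3$ is large enough, every internal node has an index $i$ with $z^*(L_i)\le\eta$. In the first case this holds because $z^*(v)\le1/k$. In the second case,
\[
2z^*(L_0)\,z^*(L_1)\le\spr_{z^*}(f)\le\frac{2C_1w\sqrt{\log(2w)}}{k}\le2\eta^2.
\]

Follow these indices from the root to a leaf. Each step halves a set holding at least a $c_1$ fraction of the current weight. So the total weight at the leaf is at most $ne^{-c_1T/2}$. On the other hand, a vertex drawn from $z^*$ is halved at most $\eta T$ times in expectation. So some vertex still has weight at least $2^{-\eta T}\ge e^{-c_1T/4}$. These two bounds give $T\le4(\ln n)/c_1$, a contradiction.
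\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:sweep}}\label{app:sweep}

Let $r(v)$ be the integer power of $2$ with $\ell_s(v)\le r(v)<2\ell_s(v)$. A \emph{cell of size $r$} is an interval $[jr,(j+1)r)$ with $j\in\mathbb Z$. Let $I_v$ be the union of the cells of size $r(v)$ that meet $[f(v)-4r(v),f(v)+4r(v)]$. Every point of $I_v$ is within $5r(v)$ of $f(v)$.

Put $S_\theta=\{v\in U:\theta\in I_v\}$. Place each other vertex of $U$ in $A_\theta$ or $B_\theta$, according as $f(v)<\theta$ or $f(v)>\theta$. If $u\in A_\theta$ and $v\in B_\theta$, then $f(v)-f(u)>4r(u)+4r(v)$, so $u$ and $v$ are not adjacent. Fix an order on $U$ by nonincreasing $r$, and use it on every $S_\theta$.

Suppose that $u,v$ are adjacent and $r(u)>r(v)$. Every point of $I_v$ is then within
\[
5r(v)+r(v)+r(u)\le4r(u)
\]
of $f(u)$, so $I_v\subseteq I_u$. Consequently, for a cell $J\subseteq I_v$ of size $r(v)$, the earlier neighbors of $v$ in $S_\theta$ form the same set $N_J(v)$ for all $\theta\in J$. This set consists of all neighbors in $U$ with larger $r$, together with the earlier neighbors $u\in U$ that have $r(u)=r(v)$ and $J\subseteq I_u$. Summing over such cells $J$, we get
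\begin{align*}
\int_\R\cost(S_\theta)\,d\theta
&=\sum_{v\in U}r(v)\sum_{J\subseteq I_v}b(v\mid N_J(v))\\
&\le2\sum_es(e)\sum_{v\in e\cap U}\ \sum_{J\subseteq I_v}b(v\mid N_J(v)).
\end{align*}

Fix a hyperedge $e$ and a size $r$. Let $e_{>r}$ and $e_{\ge r}$ be the sets of $v\in e\cap U$ with $r(v)>r$ and $r(v)\ge r$. For a cell $J$ of size $r$, list in order the vertices $v_1,\dots,v_t\in e\cap U$ with $r(v_i)=r$ and $J\subseteq I_{v_i}$. Since $N_J(v_i)\supseteq e_{>r}\cup\{v_1,\dots,v_{i-1}\}$, submodularity and monotonicity give
\[
\sum_ib(v_i\mid N_J(v_i))\le b(e_{\ge r})-b(e_{>r}).
\]
The vertices of $e$ with $r(v)=r$ have $f$-values within $2r$ of one another. Their sets $I_v$ therefore lie in an interval of length $12r$, so at most $12$ cells contribute. Summing over $r$ telescopes to at most $12\,b(e)\le12$. The integral is thus at most $24|s|$. \qed

\section{Proof of Lemma~\ref{lem:arv}}\label{app:arv}

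\paragraph{General case.} We use the random partition theorem of \cite{CKR,FRT}. It states that, for any $D>0$, an $m$-point pseudometric has a random partition into sets of diameter at most $D$ such that each ball of radius $t$ is split with probability $O(t\log m/D)$.

Take $D=1/32$ and $t=c/\log m$, for a small constant $c$. Call a point \emph{padded} if its ball of radius $t$ is not split. For some partition, the points that are not padded have mass at most $1/128$. A class of mass $p$ forces the average to be at most $1/32+2(1-p)$, so $p\le63/64$. Divide the classes into two groups of mass at least $1/64$. Let $A$ and $B$ be the padded points of the two groups. They have mass at least $1/128$ each and are at distance at least $t$.

\paragraph{Spherical case.} The main theorem of \cite{ARV} states the following. For every $a>0$ there is $a'>0$ such that, if the squared distances of $M$ unit vectors satisfy the triangle inequality and have average at least $a$, then there are two sets of at least $a'M$ vectors at squared distance at least $a'/\sqrt{\log M}$. The sets can be found in randomized polynomial time. Since they can be checked, repetition gives a zero-error algorithm.

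Here the squared distance is $2\sigma$. Take $a=1/16$ and $\tau=\min\{1/64,a'/2\}$, and replace each point $p$ by $\lceil y(p)m/\tau\rceil$ copies. There are $O(m)$ copies, and their uniform measure is within total variation $\tau$ of $y$. So their average $\sigma$-distance is at least $1/16-2\tau\ge1/32$, and the theorem applies. The points underlying the two sets have $y$-mass at least $a'/2$ each and are at distance $\Omega(1/\sqrt{\log m})$. \qed

\section{Proof of Lemma~\ref{lem:place}}\label{app:place}

Write $\phi=\phi(H)$. Fix a measure $z$ and a routing of congestion at most $2/\phi$. After a small perturbation we may take all probabilities to be rational. These data depend only on $H$.

Draw all homes independently from $z$. Given the homes, draw the path of each incidence independently from the routing, conditioned on its ends. Let $X_e$ be the number of paths that meet $e$. There are at most $3m$ incidences, so $\E X_e\le6m/\phi$.

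Two paths are independent unless their incidences share a variable or a clause, and each incidence shares one with at most four others. Hence $\mathrm{Var}\,X_e\le15m$, and
\[
\E\sum_e(X_e-\E X_e)^2\le15|E|m.
\]
When the squares are expanded, each term depends on a bounded number of random choices, each from a fixed finite set. The method of conditional expectations therefore finds, in polynomial time, an outcome for which the sum is at most $15|E|m$. For this outcome, $X_e\le6m/\phi+\sqrt{15|E|m}$ for every $e$. This is at most $7m/\phi$ when $m$ is large. \qed

\end{document}
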